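\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Thick sets and Schr\"odinger equations in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the observability of Schr\"odinger equations in $\R^n$, $n\ge1$, from arbitrary measurable sets. First, a set observes the free equation with an arbitrarily small loss of derivatives, at any time, if and only if it is thick. Second, for the Hermite equation, thickness along the classical trajectories during a time $T$ is necessary for observability at time $T$, and it is sufficient up to an arbitrarily small loss. No regularity or periodicity of the set is assumed.

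Both results follow from a weighted inequality. Up to a factor $N^\varepsilon$, where $N$ is the frequency, a weighted $L^2$ norm of a free wave dominates the total mass of its wave packets, each packet being counted with the geometric mean of the weight along its path. We do not remove the small loss.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge1$. This paper concerns the equation
\begin{equation}\label{eq}
\ii\partial_tu(t,x)=Hu(t,x),\quad t>0,\ x\in\R^n;\qquad u(0,\cdot)=f\in L^2(\R^n),
\end{equation}
in two cases: the free equation, where $H=-\Delta$, and the Hermite equation, where $H=-\Delta+|x|^2$. We write $\|\cdot\|$ for the $L^2$ norm, $|E|$ for the Lebesgue measure of $E$, $B(x,L)$ for the ball of center $x$ and radius $L$, and $D=-\ii\nabla_x$.

\subsection{Definitions}

Let $E\subset\R^n$ be measurable and let $T>0$.

\begin{itemize}
\item[($\mathbf D_1$)] We call $E$ \emph{observable at time $T$ with loss $s\ge0$} if there is $C>0$ such that
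\begin{equation}\label{obs}
\|(1+H)^{-s/2}f\|^2\le C\int_0^T\!\!\int_E|e^{-\ii tH}f|^2\dd x\dd t\quad\text{for all }f\in L^2(\R^n).
\end{equation}
When $s=0$, we simply call $E$ \emph{observable at time $T$}.

\item[($\mathbf D_2$)] We call $E$ \emph{almost observable at time $T$} if it is observable at time $T$ with loss $s$ for every $s>0$.

\item[($\mathbf D_3$)] We call $E$ \emph{thick} if there are $\gamma,L>0$ such that $|E\cap B(x,L)|\ge\gamma$ for all $x\in\R^n$.

\item[($\mathbf D_4$)] We call $E$ \emph{thick along the harmonic trajectories in time $T$} if there are $\gamma,L>0$ such that
\begin{equation}\label{traj}
\int_0^T\big|E\cap B(y\cos2t+v\sin2t,L)\big|\dd t\ge\gamma\quad\text{for all }y,v\in\R^n.
\end{equation}
\end{itemize}
For the free equation, the left side of \eqref{obs} is $\|f\|_{H^{-s}(\R^n)}^2$. By the usual duality argument, almost observability then means that, for each $s>0$, any state in $H^s(\R^n)$ can be steered to any other one by a control in $L^2((0,T)\times E)$.

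\subsection{Aim and motivation}

Huang, G.~Wang and M.~Wang \cite{HWW} determined the measurable sets which are observable at some time when $n=1$. For the free equation these are the thick sets (see also \cite{MPS}, and \cite{SSY} for arbitrary times). For the Hermite equation they are the sets of positive lower density. Our aim is to treat measurable sets in every dimension.

When $n\ge2$, thickness is still necessary for the free equation \cite{HWW,MPS}, and it characterizes the observable sets of the heat equation \cite{EV,WWZZ}. The published sufficient conditions for the free equation ask for much more. They cover
\begin{itemize}
\item complements of sets of finite measure \cite{WWZ};
\item periodic open sets \cite{Wun,Tau}, and periodic measurable sets in the plane \cite{LM} (see also \cite{BZw});
\item neighborhoods of sets with the geometric control condition \cite{GJM,MPS}, and uniformly continuous weights with the comb geometric control condition \cite{GK};
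\item sets of large density at scales shrinking at infinity \cite{LY}.
\end{itemize}
Green and Kleinhenz \cite[Question 1]{GK} ask whether thickness alone suffices, under the additional assumption of uniform continuity. For measurable sets, already the case of the torus in dimension $n\ge3$ is part of a conjecture of Burq and Zhu \cite{BZ}. For confining potentials, Prouff \cite{Pr} gave a dynamical characterization which applies to sufficiently regular open sets.

\subsection{Main results}

Our first result concerns the free equation.

\begin{theorem}\label{thm-free}
Let $H=-\Delta$ and let $E\subset\R^n$ be measurable. The following are equivalent.

\noindent$(i)$ The set $E$ is thick.

\noindent$(ii)$ The set $E$ is almost observable at every time $T>0$.

\noindent$(iii)$ The set $E$ is observable at some time with some finite loss.
\end{theorem}

We add two comments.
\begin{itemize}
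\item[($\mathbf a_1$)] In $(ii)$, the constant in \eqref{obs} depends only on $n,\gamma,L,T$ and $s$. Data with frequencies at most $N$ are thus observed at a cost $C_\varepsilon N^\varepsilon$. The Logvinenko--Sereda theorem \cite{Kov} gives the cost $e^{CN}$.

\item[($\mathbf a_2$)] We do not reach the endpoint $s=0$. Thus the exact analogue of the theorem of \cite{HWW} is not proved here. Theorem \ref{thm-free} shows that, if it fails, it fails by less than any power of the frequency.
\end{itemize}

Our second result concerns the Hermite equation.

\begin{theorem}\label{thm-herm}
Let $H=-\Delta+|x|^2$, let $E\subset\R^n$ be measurable, and let $T>0$.

\noindent$(i)$ If $E$ is observable at time $T$, then it is thick along the harmonic trajectories in time $T$.

\noindent$(ii)$ If $E$ is thick along the harmonic trajectories in time $T$, then it is almost observable at time $T$.
\end{theorem}

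For example, the intersection of any thick set with a half space satisfies \eqref{traj} for all $T>\pi/2$. This is the threshold found in \cite{HWW} for a half space with a ball removed.

Both theorems rest on our third result. Define the wave packet transform
\begin{equation}\label{W}
Wf(y,v):=\big(e^{-|D-v|^2/2}f\big)(y),\qquad y,v\in\R^n.
\end{equation}
It measures the part of $f$ which the free flow carries along the line $x=y+2tv$.

\begin{theorem}\label{thm-weight}
There is a positive continuous function $\Theta$ on $\R^{1+n}$, with integral one, which has the following property. For all $\varepsilon,\Lambda>0$ there is $C=C(n,\varepsilon,\Lambda)$ such that
\begin{multline}\label{weight}
\int_{|v-v_0|\le N}\int_{\R^n}|Wf(y,v)|^2\exp\Big(\int_{\R^{1+n}}\Theta(t,x-y-2tv)\,\varphi(t,x)\dd t\dd x\Big)\dd y\dd v\\
\le CN^\varepsilon\int_{\R^{1+n}}|e^{\ii t\Delta}f(x)|^2e^{\varphi(t,x)}\frac{\dd t\dd x}{1+t^2}
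\end{multline}
for all $N\ge2$, $v_0\in\R^n$, $f\in L^2(\R^n)$ and all measurable $\varphi$ with $0\le\varphi\le\Lambda\log N$.
\end{theorem}

The next notes describe this inequality and its proof.
\begin{itemize}
\item[($\mathbf b_1$)] The weight $e^\varphi$ has no smoothness or convexity, and it may oscillate on the scale of the wavelength. One can view \eqref{weight} as a lower counterpart of the upper bounds of Mizohata--Takeuchi type \cite{CIW}.

\item[($\mathbf b_2$)] Along each line $x=y+2tv$, a free wave is, up to a phase, the boundary value of a function holomorphic in a half plane. Jensen's inequality therefore gives \eqref{weight} for one velocity $v$ at a time. This use of Jensen's inequality is classical in the theory of the uncertainty principle \cite{HJ}. Summing over $v$ costs a factor $N^n$, and the task is to reduce this factor to $N^\varepsilon$.

\item[($\mathbf b_3$)] Suppose that the best exponent is positive. To each cube of velocities we attach a quadratic form, which records the directions in which the average of $\varphi$ along the corresponding tubes still oscillates. Its rank cannot increase as the cube shrinks, so it is the same at two consecutive scales. Between these scales, we use orthogonality in the directions without oscillation. In the other directions only few subcubes occur, and we use Jensen's inequality. An entropy argument turns this gain into a smaller exponent.

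\item[($\mathbf b_4$)] Several ideas are borrowed. Improving a best exponent through parabolic rescaling is the scheme of decoupling theory \cite{BD}. The special role of hyperplanes of frequencies is familiar from \cite{BG} and from the cluster decompositions in \cite{BZ}. Estimating tube averages by Plancherel's theorem is in the spirit of \cite{GSW}, and the passage between weighted inequalities and entropy is in the spirit of \cite{CC}. No result of these papers is used.
\end{itemize}

\subsection{Supplemental results}

The method also applies to observation sets which move with time, and to functions with spectrum in a thin annulus.

\begin{theorem}\label{thm-moving}
Let $\Omega\subset(0,T)\times\R^n$ be measurable. The following are equivalent.

\noindent$(i)$ There are $\gamma,L>0$ such that $|\{(t,x)\in\Omega:|x-y-2tv|\le L\}|\ge\gamma$ for all $y,v\in\R^n$.

\noindent$(ii)$ For every $\varepsilon>0$ there is $C$ such that $\|f\|^2\le CN^\varepsilon\int_\Omega|e^{\ii t\Delta}f|^2$ whenever $N\ge2$ and the Fourier transform of $f\in L^2(\R^n)$ is supported in some ball of radius $N$.
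\end{theorem}

\begin{theorem}\label{thm-annulus}
For $\gamma,b,\varepsilon>0$ there is $C=C(n,\gamma,b,\varepsilon)$ with the following property. Let $\lambda,R>0$ with $\lambda R\ge4$. Suppose that $|E\cap\mathcal T|\ge\gamma|\mathcal T|$ for every cylinder $\mathcal T\subset\R^n$ of length $R$ and radius $(R/\lambda)^{1/2}$. Then every $f\in L^2(\R^n)$ with Fourier support in $\{\,||\xi|-\lambda|\le b/R\}$ satisfies
\[
\|f\|^2\le C(\lambda R)^\varepsilon\int_E|f|^2\dd x .
\]
\end{theorem}

Without the factor $(\lambda R)^\varepsilon$, such estimates are proved in \cite{GJM} for neighborhoods of sets with the geometric control condition, and in \cite{GK} for uniformly continuous weights and $R\sim\lambda^\beta$, $0\le\beta<1$.

\subsection{Plan of the paper}

Section \ref{sec2} contains the core of the paper, a weighted inequality for functions with spectrum in a solid paraboloid. Section \ref{sec3} derives Theorems \ref{thm-weight} and \ref{thm-free} from it. Section \ref{sec4} proves Theorem \ref{thm-herm}, and Section \ref{sec5} proves the supplemental results.

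\section{A weighted inequality for the solid paraboloid}\label{sec2}

In this section, integrals with no stated domain and all convolutions are over $\R^{1+n}$, unless the context says otherwise. We write
\[
F(t,x)=\int e^{\ii(x\cdot\xi-t\tau)}\widehat F(\tau,\xi)\dd\tau\dd\xi,
\]
call the support of $\widehat F$ the spectrum of $F$, and let functions of $(\tau,\xi)$ act as Fourier multipliers. Let $\cH$ be the space of all $F\in L^2(\R^{1+n})$ with spectrum in $\{\tau\ge|\xi|^2\}$. For $v\in\R^n$ and $w>0$, set
\[
\ell_v(\tau,\xi):=\tau-2v\cdot\xi+|v|^2=(\tau-|\xi|^2)+|\xi-v|^2,\qquad F_{v,w}:=e^{-\ell_v/w^2}F\quad(F\in\cH).
\]

Next we define averages along tubes. Let $P_s(r)=s/(\pi(s^2+r^2))$, and let $\pi_{v,s}$ be the image of the measure $P_s(r)\dd r$ under the map $r\mapsto r(1,2v)\in\R^{1+n}$. Fix unit vectors $z_0,\dots,z_n\in\R^n$ which are the vertices of a regular simplex centered at $0$. Put
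\[
k_{v,w}:=\pi_{v+wz_0,s}*\dots*\pi_{v+wz_n,s},\quad\text{where }s=\frac1{(n+1)w^2};\qquad k:=k_{0,1}.
\]
In the basis $(1,2z_0),\dots,(1,2z_n)$, the measure $k$ is a product of Cauchy distributions. Hence it has a positive, smooth and even density, with
\begin{equation}\label{k1}
\int k=1,\qquad|\nabla k|\le Ck,\qquad\int k(t,x)\log(2+|t|+|x|)<\infty .
\end{equation}
Moreover,
\begin{equation}\label{k2}
k_{v,w}(t,x)=w^{n+2}k\big(w^2t,\,w(x-2tv)\big).
\end{equation}
Convolution with $k_{v,w}$ is the Fourier multiplier
\begin{equation}\label{k3}
\exp\Big(-s\sum_{i=0}^n|\tau-2(v+wz_i)\cdot\xi|\Big)\le\exp\Big(-c\,\frac{|\tau-2v\cdot\xi|}{w^2}-c\,\frac{|\xi|}{w}\Big).
\end{equation}
The inequality holds because $(a,y)\mapsto\sum_i|a-2z_i\cdot y|$ is a norm on $\R^{1+n}$.

All cubes are half-open with sides parallel to the axes. For $N\ge1$ and $M>0$, let $A(N,M)$ be the least constant such that
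\begin{equation}\label{defA}
\sum_{v\in\cV}\int|F_{v,w}|^2e^{k_{v,w}*\varphi}\le A(N,M)\int|F|^2e^\varphi
\end{equation}
for all $F\in\cH$, all measurable $\varphi$ with $0\le\varphi\le M$, all $w>0$, and all $w$-separated sets $\cV$ contained in a cube of side $Nw$. It is nondecreasing in $N$ and $M$. The maps
\[
F\mapsto e^{-\ii(a\cdot x+|a|^2t)}F(t,x+2ta),\qquad F\mapsto F(w^{-2}t,w^{-1}x)
\]
preserve $\cH$. Together with \eqref{k2}, they show that it is enough to test \eqref{defA} with $w=1$ and $\cV\subset[0,N)^n$.

\begin{theorem}\label{thm-A}
For all $\varepsilon,\Lambda>0$ there is $C=C(n,\varepsilon,\Lambda)$ such that $A(N,\Lambda\log N)\le CN^\varepsilon$ for all $N\ge2$.
\end{theorem}

\subsection{Preliminaries}

Let $G$ belong to the Hardy space $H^2$ or $H^\infty$ of the lower half plane. Then $\log|G(t-\ii s)|\le(P_s*\log|G|)(t)$, with convolution on $\R$; see \cite[Chapter II]{Gar}. By convexity of the exponential,
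\begin{equation}\label{jensen}
|G(t-\ii s)|^2e^{(P_s*\psi)(t)}\le\big(P_s*(|G|^2e^\psi)\big)(t)
\end{equation}
for every real $\psi\in L^1(\R,P_1(r)\dd r)$. We call a measurable function $\varphi$ on $\R^{1+n}$ \emph{admissible} if $-C\log(2+|t|+|x|)\le\varphi(t,x)\le C$ for some $C$. Convolution with $\pi_{v,s}$ preserves this class.

\begin{lemma}\label{lem-J}
Let $F\in\cH$, let $\varphi$ be admissible, and suppose that $|\xi-v|\ge dw$ on the spectrum of $F$, where $d\ge0$. Then
\[
\int|F_{v,w}|^2e^{k_{v,w}*\varphi}\le e^{4-d^2}\int|F|^2e^\varphi .
\]
In particular, $A(N,M)\le CN^n$ with $C=C(n)$.
\end{lemma}

\begin{proof}
Suppose first that $\ell_a\ge b$ on the spectrum of $F$, for some $a\in\R^n$ and $b\in\R$. The function
\[
G(t,y):=e^{-\ii t(|a|^2-b)}F(t,y+2ta)=\int e^{\ii y\cdot\xi}e^{-\ii t(\ell_a-b)}\widehat F\dd\tau\dd\xi
\]
is, for almost every $y$, in $H^2$ of the lower half plane. Also $|G(t-\ii s,y)|=e^{sb}|e^{-s\ell_a}F|(t,y+2ta)$. Apply \eqref{jensen} with $\psi(t)=\varphi(t,y+2ta)$ and integrate in $t$ and $y$. This gives
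\begin{equation}\label{onedir}
\int|e^{-s\ell_a}F|^2e^{\pi_{a,s}*\varphi}\le e^{-2sb}\int|F|^2e^\varphi .
\end{equation}
On the spectrum of $F$ we have $\ell_{v+wz_i}\ge|\xi-v-wz_i|^2\ge(d^2/2-1)w^2$. Since $\sum_iz_i=0$, the mean of the $n+1$ functions $\ell_{v+wz_i}$ is $\ell_v+w^2$. The lemma follows by applying \eqref{onedir} successively with $a=v+wz_0,\dots,v+wz_n$, with $s=((n+1)w^2)^{-1}$ and $b=(d^2/2-1)w^2$.
\end{proof}

The second lemma relates two scales.

\begin{lemma}\label{lem-scale}
Let $K\ge2$, $w'=w/K$ and $|v-v_0|\le\sqrt n\,w$. Put
\[
\tilde v:=v_0+\frac{v-v_0}{1-K^{-2}},\qquad\tilde w:=\frac{w'}{\sqrt{1-K^{-2}}}.
\]
Then $F_{v,w'}=c_0\,(F_{v_0,w})_{\tilde v,\tilde w}$ for all $F\in\cH$, with a constant $c_0\in[1,e^{2n}]$. Moreover, uniformly in $v$, $v_0$ and $w$,
\begin{equation}\label{close}
\|k_{\tilde v,\tilde w}-k_{v,w'}\|_{L^1}+\|k_{v,w'}*k_{v_0,w}-k_{v,w'}\|_{L^1}\to0\quad\text{as }K\to\infty .
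\end{equation}
\end{lemma}

\begin{proof}
Since $v=K^{-2}v_0+(1-K^{-2})\tilde v$, we have
\[
\frac{\ell_{v_0}}{w^2}+\frac{\ell_{\tilde v}}{\tilde w^2}=\frac{\ell_v}{w'^2}+\frac{|v-v_0|^2}{(1-K^{-2})w^2}.
\]
This proves the first claim. The change of variables $(t,x)\mapsto(w'^2t,w'(x-2tv))$ carries the measure $k_{a,r}$ to $k_{(a-v)/w',\,r/w'}$. Thus $k_{v,w'}$ becomes $k$. Since $|\tilde v-v|\le Cw'/K$, the measure $k_{\tilde v,\tilde w}$ becomes the image of $k$ under a linear map at distance $O(1/K)$ from the identity. The measure $k_{v_0,w}$ becomes the image of $k$ under a linear map of norm $O(1/K)$. Now \eqref{close} follows, because invertible linear maps and translations act continuously on $L^1$.
\end{proof}

\subsection{Counting cubes near hyperplanes}

Let $\nu$ be a positive measure of mass at most one on $\mathbb S^{n-1}\times\R$. We think of a point $(\theta,s)$ as the hyperplane $\{v:v\cdot\theta=s\}$. For a cube $\sigma\subset\R^n$ of side $w$ and center $v_\sigma$, define the quadratic form
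\begin{equation}\label{q}
q_\sigma(y):=\int\frac{(y\cdot\theta)^2}{(1+d_\sigma(\theta,s)/w)^2}\dd\nu(\theta,s),\qquad d_\sigma(\theta,s):=\inf_{v\in\sigma}|v\cdot\theta-s| .
\end{equation}
Note that $q_{\sigma'}\le q_\sigma$ when $\sigma'\subset\sigma$. We write $\Pi_U$ for the orthogonal projection onto a subspace $U\subset\R^n$.

\begin{lemma}\label{lem-count}
Let $U\subset\R^n$ be a subspace and $0<\delta\le1$. Let $\cF$ be a family of disjoint cubes of side $w$ such that $q_\sigma(y)\ge\delta|y|^2$ for all $\sigma\in\cF$ and $y\in U^\perp$. Then, with $C=C(n)$,
\[
\sum_{\sigma\in\cF}e^{-|\Pi_Uv_\sigma-a|/w}\le C\delta^{-n}\quad\text{for all }a\in U .
\]
\end{lemma}

\begin{proof}
Let $r=\dim U^\perp$. If $r=0$, the sum is at most $Cw^{-n}\int_{\R^n}e^{-|v-a|/w}\dd v\le C$. Let $r\ge1$. For unit vectors $\theta_1,\dots,\theta_r$, let $\mathcal J\in[0,1]$ be the absolute value of the determinant of their projections onto $U^\perp$. Expanding the determinant by multilinearity and symmetrizing, we get, for $\sigma\in\cF$,
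\begin{equation}\label{det}
\delta^r\le\det(q_\sigma|_{U^\perp})=\frac1{r!}\int\mathcal J^2\prod_{i=1}^r\frac{\dd\nu(\theta_i,s_i)}{(1+d_\sigma(\theta_i,s_i)/w)^2}.
\end{equation}
Fix $(\theta_i,s_i)_{i\le r}$ with $\mathcal J>0$. Since the cubes are disjoint,
\[
\sum_{\sigma\in\cF}\frac{e^{-|\Pi_Uv_\sigma-a|/w}}{\prod_i(1+d_\sigma(\theta_i,s_i)/w)^2}
\le\frac C{w^n}\int_{\R^n}\frac{e^{-|\Pi_Uv-a|/w}\dd v}{\prod_i(1+|v\cdot\theta_i-s_i|/w)^2}\le\frac C{\mathcal J}.
\]
For the last step, fix $\Pi_Uv$ and integrate first over $U^\perp$ in the coordinates $v\cdot\theta_i$, whose Jacobian is $\mathcal J$. Now multiply \eqref{det} by $e^{-|\Pi_Uv_\sigma-a|/w}$ and sum over $\sigma$. The resulting right side is at most $C$, because $\mathcal J\le1$ and $\nu$ has mass at most one.
\end{proof}

\subsection{A gain between two consecutive scales}\label{sec-gain}

Let $\alpha$ be the infimum of all $a\ge0$ such that
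\[
\sup_{N\ge2}N^{-a}A(N,\Lambda\log N)<\infty\quad\text{for every }\Lambda>0 .
\]
By Lemma \ref{lem-J}, $\alpha\le n$. Theorem \ref{thm-A} says that $\alpha=0$. \emph{For the rest of this section we suppose that $\alpha>0$.}

Fix an integer $J\ge12n(n+1)/\alpha$, so that $J\ge24$. Fix $\Lambda>0$. Let $N\to\infty$ through the $J^{n+2}$-th powers of integers, and put $M=\Lambda\log N$. Constants and the symbol $o(\cdot)$ may now depend on $n$, $J$ and $\Lambda$, but on nothing else. Define
\[
K_j:=N^{J^{-j-1}},\quad\delta_j:=K_j^{-6(n+1)}\quad(0\le j\le n+1);\qquad w_0:=N,\quad w_{j+1}:=w_j/K_j\quad(0\le j\le n).
\]
The $K_j$ are integers, and
\begin{equation}\label{param}
w_{n+1}\ge N^{9/10},\qquad\delta_j=o(\delta_{j+1}),\qquad\delta_{j+1}^{-n}\le K_j^{\alpha/2}\quad(0\le j\le n).
\end{equation}
Let $\cD_j$ be the partition of $[0,N)^n$ into cubes of side $w_j$. These partitions are nested. For $\sigma\in\cD_j$ we write $F_\sigma:=F_{v_\sigma,w_j}$ and $k_\sigma:=k_{v_\sigma,w_j}$. A \emph{cell} is a translate of $[0,1/N)\times[0,1)^n$ by a point of $N^{-1}\Z\times\Z^n$.

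\begin{proposition}\label{prop-gain}
Let $N$ be large and let $0\le\varphi\le M$ be measurable. For each $\sigma\in\cD_1\cup\dots\cup\cD_{n+1}$ there are a union of cells $G_\sigma$ and a function $0\le h_\sigma\le M$, equal to $k_\sigma*\varphi$ outside $G_\sigma$, such that the following hold.

\noindent$(i)$ For each $v\in[0,N)^n$, the $n+1$ sets $G_\sigma$ with $\sigma\ni v$ cover $\R^{1+n}$.

\noindent$(ii)$ For each $\sigma$ and each cell $Q$, we have $\int_Q|h_\sigma-k_\sigma*\varphi|=o(M)|Q|$.

\noindent$(iii)$ For $0\le j\le n$ and $F\in\cH$,
\[
\sum_{\sigma\in\cD_{j+1}}\int_{G_\sigma}|F_\sigma|^2e^{h_\sigma}\le CK_j^{\alpha/2}\sum_{\sigma\in\cD_j}\int|F_\sigma|^2e^{k_\sigma*\varphi}.
\]
\end{proposition}

\begin{proof}
The construction is done in each cell separately. Fix a cell $Q$ and let $\varphi_Q=\varphi\one_Q$. We proceed in five steps.

\smallskip
\noindent{\it Step 1. We define the sets $G_\sigma$ and prove $(i)$.}

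Let $\nu$ be the image of the measure $(2\pi)^{n+1}M^{-2}|Q|^{-1}|\widehat{\varphi_Q}|^2\dd\tau\dd\xi$ under the map
\[
(\tau,\xi)\mapsto(\theta,s)=\Big(\frac\xi{|\xi|},\frac\tau{2|\xi|}\Big).
\]
By Plancherel's theorem, its mass is at most one. Define $q_\sigma$ by \eqref{q}. For $\sigma\in\cD_j$, let $r(\sigma)$ be the number of eigenvalues of $q_\sigma$ which are at least $\delta_j$. If $\sigma'\in\cD_{j+1}$ is contained in $\sigma\in\cD_j$, then $r(\sigma')\le r(\sigma)$, since $q_{\sigma'}\le q_\sigma$ and $\delta_{j+1}\ge\delta_j$. We include $Q$ in $G_{\sigma'}$ if and only if $r(\sigma')=r(\sigma)$.

A point $v$ lies in a chain of $n+2$ nested cubes, and $r$ takes values in $\{0,\dots,n\}$. So $r$ agrees on two consecutive cubes of the chain. This proves $(i)$.

From now on we also fix $0\le j\le n$ and $\sigma\in\cD_j$. Write $w=w_j$, $w'=w_{j+1}$, $K=K_j$ and
\[
\cF:=\{\sigma'\in\cD_{j+1}:\ \sigma'\subset\sigma,\ Q\subset G_{\sigma'}\}.
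\]
Let $U$ be the span of the eigenvectors of $q_\sigma$ with eigenvalue less than $\delta_j$. Then $\dim U=n-r(\sigma)$.

\smallskip
\noindent{\it Step 2. We show that}
\begin{equation}\label{few}
\sum_{\sigma'\in\cF}c_{\sigma',a}\le CK^{\alpha/2}\quad\text{for all }a\in U,\quad\text{where }c_{\sigma',a}:=e^{-|\Pi_Uv_{\sigma'}-a|/w'}.
\end{equation}

Let $\sigma'\in\cF$, and suppose that a unit vector $z\in U^\perp$ has $q_{\sigma'}(z)<\delta_{j+1}/4$. For $y\in U$ and $b\in\R$, not both zero, \eqref{param} gives
\[
q_{\sigma'}(y+bz)\le2q_\sigma(y)+2b^2q_{\sigma'}(z)<\delta_{j+1}|y+bz|^2 .
\]
The space $U\oplus\R z$ has dimension $n-r(\sigma)+1$, so $r(\sigma')\le r(\sigma)-1$. This contradicts $\sigma'\in\cF$. Hence $q_{\sigma'}(z)\ge\delta_{j+1}|z|^2/4$ on $U^\perp$. Now \eqref{few} follows from Lemma \ref{lem-count} and \eqref{param}.

\smallskip
\noindent{\it Step 3. We show that $g:=k_\sigma*\varphi_Q$ varies slowly along $U$.}

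We have $|\tau-2v_\sigma\cdot\xi|\ge2|\xi|d_\sigma(\theta,s)$. By \eqref{k3}, the multiplier which sends $\varphi_Q$ to $y\cdot\nabla_xg$ therefore has modulus at most
\[
|y\cdot\theta|\,|\xi|\exp\Big(-c\,\frac{|\xi|}w\Big(1+\frac{d_\sigma(\theta,s)}w\Big)\Big)\le\frac{Cw|y\cdot\theta|}{1+d_\sigma(\theta,s)/w}.
\]
Write $g_y(t,x)=g(t,x+y)$. For $y\in U$ it follows that
\begin{equation}\label{slow}
\|g_y-g\|\le\|y\cdot\nabla_xg\|\le CwM|Q|^{1/2}q_\sigma(y)^{1/2}\le Cw|y|\,\delta_j^{1/2}M|Q|^{1/2}.
\end{equation}
Define
\[
\tilde g:=\min\{g_y:\ y\in U,\ |y|\le K/w'\}.
\]
Then $0\le\tilde g\le g\le M$. The ball in this definition has radius $K^2/w$, so it has a $(Kw)^{-1}$-net $Y$ with at most $CK^{3n}$ points. By \eqref{k1} and \eqref{k2}, $|\nabla_xg|\le CwM$. Using \eqref{slow} and $\delta_j^{1/2}=K^{-3n-3}$, we obtain
\begin{equation}\label{gtilde}
0\le g-\tilde g\le\frac{CM}K+\rho,\quad\text{where }\rho:=\sum_{y\in Y}|g_y-g|\ \text{ satisfies }\ \|\rho\|\le\frac{CM}K|Q|^{1/2}.
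\end{equation}

\smallskip
\noindent{\it Step 4. We define $h_{\sigma'}$ on $Q$ and prove $(ii)$.}

Let $\sigma'\in\cF$. Take $\tilde v,\tilde w$ from Lemma \ref{lem-scale} with $v_0=v_\sigma$ and $v=v_{\sigma'}$, and put $\tilde k=k_{\tilde v,\tilde w}$. On $Q$ we set $h_{\sigma'}:=\tilde k*\tilde g$. There,
\[
k_{\sigma'}*\varphi-h_{\sigma'}=k_{\sigma'}*(\varphi-\varphi_Q)+(k_{\sigma'}-k_{\sigma'}*k_\sigma)*\varphi_Q+k_{\sigma'}*(g-\tilde g)+(k_{\sigma'}-\tilde k)*\tilde g .
\]
The second and fourth terms are $o(M)$ uniformly, by \eqref{close}. The third has mean at most $CM/K$ over $Q$, by \eqref{gtilde} and the Cauchy--Schwarz inequality. The mean over $Q$ of the first is at most
\begin{equation}\label{edge}
CM\int k_{\sigma'}(t,x)\min\{1,N|t|+|x|\}.
\end{equation}
In the variables $(t',x')=(w'^2t,w'(x-2tv_{\sigma'}))$ the kernel $k_{\sigma'}$ becomes $k$, and \eqref{param} gives
\begin{equation}\label{short}
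N|t|+|x|\le CN^{-4/5}(|t'|+|x'|).
\end{equation}
So \eqref{edge} is $o(M)$ by dominated convergence. This proves $(ii)$.

\smallskip
\noindent{\it Step 5. We prove $(iii)$.}

Let $(t_Q,x_Q)$ be the center of $Q$ and set
\[
\omega_Q(t,x):=(1+N|t-t_Q|+|x-x_Q|)^{-n-2}.
\]
Then $\omega_Q\ge c$ on $Q$ and $\sum_Q\omega_Q\le C$. The estimate \eqref{short} also holds with $\tilde v,\tilde w$ in place of $v_{\sigma'},w'$. Together with \eqref{k1}, it gives
\begin{equation}\label{omega}
\tilde k*\log\omega_Q\ge\log\omega_Q-(n+2)\int\tilde k\,\log(1+N|t|+|x|)\ge\log\omega_Q-C .
\end{equation}

Identify $U$ isometrically with $\R^l$. Fix $\chi\in C_c^\infty((-1,1)^l)$ whose integer translates sum to one. For $a\in w'\Z^l\subset U$, put
\[
F^a:=\chi\big((\Pi_UD-a)/w'\big)F_\sigma\in\cH,\qquad X_a^2:=\int|F^a|^2e^{\tilde g}\omega_Q .
\]
Then $F_\sigma=\sum_aF^a$ in $L^2$. If $l=0$, there is just one term, $F^0=F_\sigma$. We claim that
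\begin{equation}\label{orth}
\sum_aX_a^2\le C\int|F_\sigma|^2e^g\omega_Q .
\end{equation}
This is clear if $l=0$. Otherwise,
\[
F^a(t,x)=\int_Ue^{\ii a\cdot y}\,w'^l\check\chi(w'y)F_\sigma(t,x-y)\dd y,
\]
where $\check\chi$ is a Schwartz function. Periodize the integrand with respect to $(2\pi/w')\Z^l$. Parseval's identity and the Cauchy--Schwarz inequality give the classical pointwise bound
\[
\sum_a|F^a(t,x)|^2\le C\int_Uw'^l|\check\chi(w'y)|\,|F_\sigma(t,x-y)|^2\dd y .
\]
Since $\omega_Q(t,x+y)\le(1+w'|y|)^{n+2}\omega_Q(t,x)$, we get
\[
\sum_aX_a^2\le C\int|F_\sigma|^2\omega_Q\Big(\int_Uw'^l|\check\chi(w'y)|(1+w'|y|)^{n+2}e^{\tilde g(t,x+y)}\dd y\Big)\dd t\dd x .
\]
For $|y|\le K/w'$ we have $\tilde g(t,x+y)\le g(t,x)$. The region $|y|>K/w'$ contributes at most $C\le Ce^g$ to the inner integral, because $e^{\tilde g}\le N^\Lambda$, $K$ is a fixed positive power of $N$, and $\check\chi$ decays rapidly. This proves \eqref{orth}.

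Now let $\sigma'\in\cF$. For large $N$ we have $|\tilde v-v_{\sigma'}|\le w'$ and $\tilde w\le2w'$. On the spectrum of $F^a$ we have $|\Pi_U\xi-a|\le\sqrt n\,w'$, and hence
\[
|\xi-\tilde v|\ge|\Pi_Uv_{\sigma'}-a|-(\sqrt n+1)w'.
\]
Apply Lemma \ref{lem-J} to $F^a$ and the admissible function $\tilde g+\log\omega_Q$. By \eqref{omega},
\[
\Big(\int_Q|(F^a)_{\tilde v,\tilde w}|^2e^{h_{\sigma'}}\Big)^{1/2}\le Cc_{\sigma',a}X_a .
\]
By Lemma \ref{lem-scale}, $F_{\sigma'}=c_0\sum_a(F^a)_{\tilde v,\tilde w}$. Since $\sum_ac_{\sigma',a}\le C$, it follows that
\[
\int_Q|F_{\sigma'}|^2e^{h_{\sigma'}}\le C\Big(\sum_ac_{\sigma',a}X_a\Big)^2\le C\sum_ac_{\sigma',a}X_a^2 .
\]
Sum over $\sigma'\in\cF$, and use \eqref{few}, \eqref{orth} and $g\le k_\sigma*\varphi$:
\[
\sum_{\sigma'\in\cF}\int_Q|F_{\sigma'}|^2e^{h_{\sigma'}}\le CK^{\alpha/2}\int|F_\sigma|^2e^{k_\sigma*\varphi}\omega_Q .
\]
Summing over $\sigma\in\cD_j$ and over all cells $Q$ gives $(iii)$.
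\end{proof}

\subsection{Proof of Theorem \ref{thm-A}}

We keep the assumption $\alpha>0$ and the notation of Subsection \ref{sec-gain}. Proposition \ref{prop-gain} only says that $h_\sigma$ is close to $k_\sigma*\varphi$ in the mean, and $F_\sigma$ could concentrate where the two differ. For this reason we work with logarithmic means against densities which are essentially constant on cells.

Let $\cV\subset[0,N)^n$ be nonempty and $1$-separated, let $0\le\varphi\le M$, and let $F\in\cH$ satisfy $\int|F|^2e^\varphi=1$. We have to bound the positive number
\[
Z:=\sum_{v\in\cV}\int|F_{v,1}|^2e^{k_{v,1}*\varphi}.
\]
By the definition of $\alpha$ (and Lemma \ref{lem-J} when $b=0$),
\begin{equation}\label{apriori}
A(2N^b,M)\le N^{\alpha b+o(1)}\quad\text{for each fixed }b\ge0 .
\end{equation}

\smallskip
\noindent{\it Step 1. We choose a scale.}

Put
\[
\mu_v:=Z^{-1}|F_{v,1}|^2e^{k_{v,1}*\varphi},\qquad m_\sigma:=\sum_{v\in\cV\cap\sigma}k_{v,1}*\mu_v .
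\]
Below we only consider cubes $\sigma$ which meet $\cV$, so that $m_\sigma>0$ everywhere. For each $j$ we have $\sum_{\sigma\in\cD_j}\int m_\sigma=\sum_v\int\mu_v=1$. By \eqref{k1}, \eqref{k2} and $|v|\le\sqrt n\,N$,
\begin{equation}\label{flat}
\sup_Qm_\sigma\le C\inf_Qm_\sigma\quad\text{for every cell }Q .
\end{equation}
Take $G_\sigma$ and $h_\sigma$ from Proposition \ref{prop-gain}. By part $(i)$ of that proposition, there is $j\in\{0,\dots,n\}$ such that
\[
\beta:=\sum_{\sigma\in\cD_{j+1}}\int_{G_\sigma}m_\sigma\ge\frac1{n+1}.
\]
Fix such a $j$ and put $w=w_{j+1}$. From now on, sums over $\sigma$ run over $\cD_{j+1}$. Define
\[
\psi_\sigma:=\min\big\{M,\ \log^+(m_\sigma/|F_\sigma|^2)\big\},
\]
with $\psi_\sigma=M$ where $F_\sigma=0$.

\smallskip
\noindent{\it Step 2. We treat the scales between $1$ and $w$, and show that}
\begin{equation}\label{bottom}
\log Z\le\alpha\log w+\sum_\sigma\int m_\sigma(\varphi-\psi_\sigma)+o(\log N).
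\end{equation}

We have $0\le\psi_\sigma\le M$ and $|F_\sigma|^2e^{\psi_\sigma}\le|F_\sigma|^2+m_\sigma$. Since $\ell_v\ge|\xi-v|^2$ on the spectrum of $F$, Plancherel's theorem gives $\sum_\sigma\|F_\sigma\|^2\le C\|F\|^2\le C$. Hence
\[
\sum_\sigma\int|F_\sigma|^2e^{\psi_\sigma}\le C .
\]
For $v\in\cV\cap\sigma$, apply Lemma \ref{lem-scale} with $v_0=v_\sigma$, $K=w$ and $w'=1$. The resulting points $\tilde v$ are $\tilde w$-separated and lie in a cube of side $2w\tilde w$. So \eqref{defA} applies to $F_\sigma$, $\psi_\sigma$ and these points. With \eqref{close} and \eqref{apriori}, this yields
\[
\sum_\sigma\sum_{v\in\cV\cap\sigma}\int|F_{v,1}|^2e^{k_{v,1}*\psi_\sigma}\le Ce^{o(M)}A(2w,M)\le w^\alpha N^{o(1)}.
\]
By convexity of the exponential, and since $k_{v,1}$ is even, the left side is
\[
Z\sum_\sigma\sum_{v\in\cV\cap\sigma}\int\mu_v\,e^{k_{v,1}*(\psi_\sigma-\varphi)}\ge Z\exp\Big(\sum_\sigma\int m_\sigma(\psi_\sigma-\varphi)\Big).
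\]
This proves \eqref{bottom}.

\smallskip
\noindent{\it Step 3. We treat the scales between $w$ and $N$, and show that}
\begin{equation}\label{top}
\sum_\sigma\int m_\sigma(\varphi-\psi_\sigma)\le\alpha\log\frac Nw-\frac{\alpha\beta}2\log K_j+o(\log N).
\end{equation}

By \eqref{close}, $\|k_\sigma*m_\sigma-m_\sigma\|_{L^1}=o(1)\int m_\sigma$. Using also \eqref{flat} and Proposition \ref{prop-gain} $(ii)$, we find
\begin{equation}\label{swap}
\sum_\sigma\int m_\sigma\varphi=\sum_\sigma\int m_\sigma\,(k_\sigma*\varphi)+o(M)=\sum_\sigma\int m_\sigma h_\sigma+o(M).
\end{equation}
Next,
\[
h_\sigma-\psi_\sigma\le\log\big(1+|F_\sigma|^2e^{h_\sigma}/m_\sigma\big).
\]
Indeed, the left side is nonpositive where $\psi_\sigma=M$, and $\psi_\sigma\ge\log(m_\sigma/|F_\sigma|^2)$ elsewhere. Put
\[
S_1:=\sum_\sigma\int_{G_\sigma}|F_\sigma|^2e^{h_\sigma},\qquad S_2:=\sum_\sigma\int_{\R^{1+n}\setminus G_\sigma}|F_\sigma|^2e^{k_\sigma*\varphi}.
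\]
We use the concavity of the logarithm on the sets $G_\sigma$, of total mass $\beta$, and separately on their complements:
\begin{align}
\sum_\sigma\int m_\sigma(h_\sigma-\psi_\sigma)&\le\beta\log\Big(1+\frac{S_1}\beta\Big)+(1-\beta)\log\Big(1+\frac{S_2}{1-\beta}\Big)\notag\\
&\le\beta\log(1+S_1)+(1-\beta)\log(1+S_2)+\log2 .\label{concave}
\end{align}
(The terms with $1-\beta$ are absent when $\beta=1$.) Apply \eqref{defA} and \eqref{apriori} to the centers of the cubes of $\cD_{j+1}$, and then to those of $\cD_j$. Together with Proposition \ref{prop-gain} $(iii)$ and $w_j=K_jw$, this gives
\[
1+S_2\le\Big(\frac Nw\Big)^\alpha N^{o(1)},\qquad1+S_1\le K_j^{\alpha/2}\Big(\frac N{w_j}\Big)^\alpha N^{o(1)}=K_j^{-\alpha/2}\Big(\frac Nw\Big)^\alpha N^{o(1)}.
\]
These bounds, \eqref{swap} and \eqref{concave} prove \eqref{top}.

\smallskip
\noindent{\it Step 4. We conclude.}

By \eqref{bottom} and \eqref{top}, and since $K_j\ge K_n$,
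\[
Z\le N^{\alpha'+o(1)},\qquad\text{where }\alpha':=\alpha\Big(1-\frac1{2(n+1)J^{n+1}}\Big).
\]
The bound is uniform in $F$, $\varphi$ and $\cV$. Thus $A(N,\Lambda\log N)\le N^{\alpha'+o(1)}$ along our sequence of $N$. Consecutive terms of this sequence have bounded ratio, so by monotonicity the bound holds for all $N\to\infty$. The number $\alpha'<\alpha$ does not depend on $\Lambda$, which was arbitrary. This contradicts the definition of $\alpha$. Hence $\alpha=0$.\qed

\section{Proofs of Theorems \ref{thm-weight} and \ref{thm-free}}\label{sec3}

\subsection{Proof of Theorem \ref{thm-weight}}

Since $(1+\ii t)^{-1}=\int_0^\infty e^{-s}e^{-\ii ts}\dd s$, the function $F:=(1+\ii t)^{-1}e^{\ii t\Delta}f$ belongs to $\cH$, and
\[
F_{v,2}=(5/4+\ii t)^{-1}e^{\ii t\Delta}e^{-|D-v|^2/4}f .
\]
Apply Theorem \ref{thm-A} with $w=2$ and $\cV=(v_1+2\Z^n)\cap B(v_0,N)$, and integrate over $v_1\in[0,2)^n$. We get
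\begin{equation}\label{averaged}
\int_{|v-v_0|\le N}\int_{\R^{1+n}}|F_{v,2}|^2e^{k_{v,2}*\varphi}\dd t\dd x\dd v\le CN^\varepsilon\int_{\R^{1+n}}|e^{\ii t\Delta}f|^2e^\varphi\frac{\dd t\dd x}{1+t^2}.
\end{equation}
For fixed $y$ and $v$, the function
\[
G(t):=\big(e^{-(1/4+\ii t)|D-v|^2}f\big)(y)
\]
is bounded and holomorphic in the lower half plane. It satisfies $G(-\ii/4)=Wf(y,v)$, and $|G(t)|=|5/4+\ii t|\,|F_{v,2}(t,y+2tv)|$ for real $t$. Let $\psi(t)=(k_{v,2}*\varphi)(t,y+2tv)$. By \eqref{jensen},
\[
|Wf(y,v)|^2e^{(P_{1/4}*\psi)(0)}\le C\int_\R\big(|F_{v,2}|^2e^{k_{v,2}*\varphi}\big)(t,y+2tv)\dd t .
\]
By \eqref{k2}, $(P_{1/4}*\psi)(0)$ is the exponent on the left of \eqref{weight}, with
\[
\Theta(t,x):=\int_\R P_{1/4}(r)\,k_{0,2}(t-r,x)\dd r .
\]
This function is positive and continuous, with integral one. Integrating in $y$ and $v$ and using \eqref{averaged}, we obtain \eqref{weight}.\qed

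\subsection{From weights to observation sets}

For a measurable set $\Omega\subset\R^{1+n}$, put
\[
a_\Omega(y,v):=\int_\Omega\Theta(t,x-y-2tv)\dd t\dd x .
\]
Let $\varepsilon,\delta>0$. Apply Theorem \ref{thm-weight} to $\varphi=\varepsilon(\log N)\one_\Omega$, with the exponent $\varepsilon\delta/2$ in place of $\varepsilon$, and divide by $N^{\varepsilon\delta}$. We obtain, with $C=C(n,\varepsilon,\delta)$,
\begin{equation}\label{sets}
\iint_{\{|v-v_0|\le N,\ a_\Omega\ge\delta\}}|Wf|^2\dd y\dd v\le CN^\varepsilon\int_\Omega|e^{\ii t\Delta}f|^2+CN^{-\varepsilon\delta/2}\|f\|^2 .
\end{equation}
Suppose now that $\Omega$ satisfies condition $(i)$ of Theorem \ref{thm-moving}. Since $\Theta$ is positive and continuous, $a_\Omega\ge\delta$ everywhere for some $\delta=\delta(n,\gamma,L,T)>0$. By Plancherel's theorem,
\[
\iint_{\{|v-v_0|\le2N\}}|Wf|^2\dd y\dd v\ge c\,\|\one_{\{|D-v_0|\le N\}}f\|^2 .
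\]
So \eqref{sets}, with $2N$ in place of $N$, gives for all $N\ge2$, $v_0\in\R^n$ and $f\in L^2(\R^n)$,
\begin{equation}\label{local}
\|\one_{\{|D-v_0|\le N\}}f\|^2\le CN^\varepsilon\int_\Omega|e^{\ii t\Delta}f|^2+CN^{-\varepsilon\delta/2}\|f\|^2 .
\end{equation}

The next lemma removes the last term when the set does not move. Here $H$ is either of our two operators, and $O_T(f):=\int_0^T\int_E|e^{-\ii tH}f|^2\dd x\dd t$.

\begin{lemma}\label{lem-sum}
Let $0<T'<T$, $0<\varepsilon<1$ and $\eta>0$. Suppose that
\begin{equation}\label{hyp}
\|\one_{\{H\le N^2\}}f\|^2\le C_0N^\varepsilon O_{T'}(f)+C_0N^{-\eta}\|f\|^2\quad\text{for all }N\ge2,\ f\in L^2(\R^n).
\end{equation}
Then \eqref{obs} holds with $s=\varepsilon$ and $C=C(C_0,\varepsilon,\eta,T-T')$.
\end{lemma}

\begin{proof}
Let $N_0\ge2$ satisfy $N_0^{-2}\le T-T'$, and let $N$ run over $N_0,2N_0,4N_0,\dots$. Put
\[
f_N:=\int_0^1e^{-\ii rH/N^2}f\dd r=\zeta(H/N^2)f,\qquad\zeta(\lambda):=\int_0^1e^{-\ii r\lambda}\dd r .
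\]
By Minkowski's inequality, $O_{T'}(f_N)\le O_T(f)$. We have $|\zeta|\ge1/2$ on $[0,1]$ and $|\zeta(\lambda)|\le\min\{1,2/\lambda\}$. Hence, for all $\lambda\ge0$,
\[
c\,(N_0^2+\lambda)^{-\varepsilon}\le\sum_{N:\,N^2\ge\lambda}N^{-2\varepsilon}|\zeta(\lambda/N^2)|^2\le\sum_NN^{-2\varepsilon}|\zeta(\lambda/N^2)|^2\le C(N_0^2+\lambda)^{-\varepsilon},
\]
where $c$ and $C$ depend only on $\varepsilon$. Apply \eqref{hyp} to $f_N$, multiply by $N^{-2\varepsilon}$, and sum. By the spectral theorem,
\[
c\,\|(N_0^2+H)^{-\varepsilon/2}f\|^2\le CC_0\,O_T(f)+CC_0N_0^{-\eta}\|(N_0^2+H)^{-\varepsilon/2}f\|^2 .
\]
For $N_0$ large, the last term is absorbed by the left side.
\end{proof}

\subsection{Proof of Theorem \ref{thm-free}}

It is clear that $(ii)$ implies $(iii)$.

\smallskip
\noindent{\it Step 1. $(i)$ implies $(ii)$.}

Let $E$ be thick and $T>0$. Then $\Omega=(0,T/2)\times E$ satisfies condition $(i)$ of Theorem \ref{thm-moving}. So \eqref{local}, with $v_0=0$, gives \eqref{hyp} with $T'=T/2$ for every $\varepsilon\in(0,1)$. Lemma \ref{lem-sum} gives \eqref{obs} for all $s\in(0,1)$, and hence for all $s>0$.

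\smallskip
\noindent{\it Step 2. $(iii)$ implies $(i)$.}

As in \cite{HWW,MPS}, we test \eqref{obs} on $f(x)=e^{-|x-y|^2/2}$. The left side is a positive number independent of $y$. For $0\le t\le T$ we have $|e^{\ii t\Delta}f(x)|^2\le e^{-|x-y|^2/(1+4T^2)}$. Hence, for some $c>0$ and all $y$ and $L$,
\[
c\le|E\cap B(y,L)|+\int_{|x|>L}e^{-|x|^2/(1+4T^2)}\dd x .
\]
Taking $L$ large shows that $E$ is thick.\qed

\section{Proof of Theorem \ref{thm-herm}}\label{sec4}

In this section $H=-\Delta+|x|^2$. We first recall three standard facts. For $z=(y,v)\in\R^{2n}$, let
\[
g_z(x):=e^{\ii v\cdot x-|x-y|^2/2},\qquad x_z(t):=y\cos2t+v\sin2t,\qquad\Phi_tz:=\big(x_z(t),\ v\cos2t-y\sin2t\big).
\]
First, $e^{-\ii tH}g_z$ equals $g_{\Phi_tz}$ times a constant of modulus one (see \cite{Fo}). Since $|Wf(z)|=(2\pi)^{-n/2}|\langle f,g_z\rangle|$, this gives
\begin{equation}\label{cov}
|W(e^{-\ii tH}f)(\Phi_tz)|=|Wf(z)| .
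\end{equation}
Second, Plancherel's theorem gives, for $f$ in the domain of $H$,
\begin{equation}\label{moments}
\int_{\R^{2n}}|Wf|^2\dd z=\pi^{n/2}\|f\|^2,\qquad\int_{\R^{2n}}|z|^2|Wf|^2\dd z=\pi^{n/2}\langle(H+n)f,f\rangle .
\end{equation}
Third, for $|t|<\pi/4$ the lens transform (see \cite{Tao}) gives
\begin{equation}\label{lens}
|e^{-\ii tH}f(x)|=(\cos2t)^{-n/2}\,\big|e^{\ii s\Delta}f(X)\big|,\qquad(s,X):=\Big(\frac{\tan2t}2,\frac x{\cos2t}\Big).
\end{equation}

\smallskip
\noindent{\it Step 1. We prove $(i)$.}

We have $|e^{-\ii tH}g_z(x)|^2=e^{-|x-x_z(t)|^2}$. So \eqref{obs}, with loss $0$ and $f=g_z$, yields
\[
\pi^{n/2}\le C\int_0^T|E\cap B(x_z(t),L)|\dd t+CT\int_{|x|>L}e^{-|x|^2}\dd x .
\]
For large $L$ this is \eqref{traj}.

\smallskip
\noindent{\it Step 2. Assuming \eqref{traj}, we bound $Wf$ on balls of $\R^{2n}$.}

The integrand in \eqref{traj} is bounded. So there is $T'<T$ such that \eqref{traj} holds with $T'$ and $\gamma/2$ in place of $T$ and $\gamma$. Choose an integer $I$ with $t_1:=T'/I\le\pi/8$, and put $t_i=it_1$. Let $\Omega$ be the image of $(0,t_1)\times E$ under the map $(t,x)\mapsto(s,X)$ in \eqref{lens}. For $0<t<t_1$ this map has Jacobian between $1$ and $C$. It sends $\{t\}\times B(x_z(t),L)$ into $\{s\}\times B(y+2sv,2L)$, with $0<s<1/2$. Therefore
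\[
a_\Omega(z)\ge c\int_0^{t_1}|E\cap B(x_z(t),L)|\dd t,\qquad\int_\Omega|e^{\ii s\Delta}f|^2\le C\,O_{t_1}(f).
\]
Since $x_{\Phi_{t_i}z}(t)=x_z(t_i+t)$, there is $\delta>0$ such that each $z$ satisfies $a_\Omega(\Phi_{t_i}z)\ge\delta$ for some $0\le i<I$.

Apply \eqref{sets}, with $v_0=0$ and $N=R\ge2$, to each function $e^{-\ii t_iH}f$, and add the results. The rotations $\Phi_t$ preserve Lebesgue measure and the ball $\{|z|\le R\}$. So \eqref{cov} gives, for each $\varepsilon\in(0,1)$,
\begin{equation}\label{ball}
\int_{|z|\le R}|Wf|^2\dd z\le CR^\varepsilon O_{T'}(f)+CR^{-\varepsilon\delta/2}\|f\|^2 .
\end{equation}

\smallskip
\noindent{\it Step 3. We prove $(ii)$.}

Let $N\ge2$, $R^2=2(N^2+n)$ and $\Pi=\one_{\{H\le N^2\}}$. The left side of \eqref{ball} is $\langle Sf,f\rangle$ for a bounded operator $S\ge0$. By \eqref{cov}, $S$ commutes with $e^{-\ii tH}$ for all $t$, and hence with $\Pi$. By \eqref{moments} and Chebyshev's inequality,
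\[
\langle Sf,f\rangle\ge\langle S\Pi f,\Pi f\rangle\ge\tfrac12\pi^{n/2}\|\Pi f\|^2 .
\]
Thus \eqref{ball} implies \eqref{hyp}, and Lemma \ref{lem-sum} completes the proof.\qed

\section{Proofs of the supplemental results}\label{sec5}

\subsection{Proof of Theorem \ref{thm-moving}}

Assume $(i)$, and let the Fourier transform of $f$ be supported in $B(v_0,N)$. For $N$ larger than some $N_0$, the last term of \eqref{local} is absorbed by the left side, which equals $\|f\|^2$. This gives $(ii)$ for $N\ge N_0$. The case $N<N_0$ follows from the case $N=N_0$.

Assume $(ii)$. Fix a nonzero Schwartz function $f_0$ with Fourier support in $B(0,2)$, and take $f(x)=e^{\ii v\cdot x}f_0(x-y)$. For $0\le t\le T$,
\[
|e^{\ii t\Delta}f(x)|^2=|e^{\ii t\Delta}f_0(x-y-2tv)|^2\le C(1+|x-y-2tv|)^{-n-1}.
\]
So $(ii)$ gives $c\le|\{(t,x)\in\Omega:|x-y-2tv|\le L\}|+C/L$ for all $y$, $v$ and $L$. Taking $L$ large gives $(i)$.\qed

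\subsection{Proof of Theorem \ref{thm-annulus}}

After a dilation we may assume that $\lambda=R=N\ge2$, so that the cylinders have radius one. For $N$ in a bounded range, the claim follows from the Logvinenko--Sereda theorem \cite{Kov}: a thick set controls the $L^2$ norm of functions with Fourier support in a fixed ball, with a constant depending only on the ball and on the thickness parameters. So let $N$ be large. Put
\[
\tau_0:=(N+b/N)^2,\qquad F(t,x):=(1+\ii t)^{-1}e^{-\ii t\tau_0}f(x),\qquad\cV:=\{v\in\Z^n:N/2\le|v|\le2N\}.
\]
On the Fourier support of $f$ we have $0\le\tau_0-|\xi|^2\le4b$. Hence $F\in\cH$, and
\[
\sum_{v\in\cV}\|F_{v,1}\|^2=\frac\pi2\sum_{v\in\cV}\big\|e^{-(\tau_0-|D|^2)-|D-v|^2}f\big\|^2\ge c\|f\|^2 .
\]
For $v\in\cV$ and $x\in\R^n$, let $\mathcal T$ be the cylinder of length $N$ and radius one with center $x$ and axis parallel to $v$. Each point of $\mathcal T$ lies in $B(x-2sv,2)$ for all $s$ in a subinterval of $[-1,1]$ of length $1/|v|$. So \eqref{k2} gives
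\[
(k_{v,1}*\one_{\R\times E})(t,x)\ge c\int_{-1}^1|E\cap B(x-2sv,2)|\dd s\ge\frac cN|E\cap\mathcal T|\ge\delta,
\]
with $\delta=\delta(n,\gamma)>0$. Apply Theorem \ref{thm-A}, with the exponent $\varepsilon\delta/2$, to $\varphi=\varepsilon(\log N)\one_{\R\times E}$:
\[
N^{\varepsilon\delta}\|f\|^2\le CN^{\varepsilon\delta/2}\Big(N^\varepsilon\int_E|f|^2\dd x+\|f\|^2\Big).
\]
For large $N$ the last term is absorbed, and the theorem follows.\qed

\begin{thebibliography}{99}

\bibitem{BD} J. Bourgain and C. Demeter, The proof of the $l^2$ decoupling conjecture, Ann. of Math. 182 (2015).

\bibitem{BG} J. Bourgain and L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, Geom. Funct. Anal. 21 (2011).

\bibitem{BZ} N. Burq and H. Zhu, Observability of Schr\"odinger propagators on tori in rough settings, arXiv:2509.23965.

\bibitem{BZw} N. Burq and M. Zworski, Rough controls for Schr\"odinger operators on 2-tori, Ann. H. Lebesgue 2 (2019).

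\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang, Some sharp inequalities of Mizohata--Takeuchi-type, Rev. Mat. Iberoam. 40 (2024).

\bibitem{CC} E. Carlen and D. Cordero-Erausquin, Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities, Geom. Funct. Anal. 19 (2009).

\bibitem{EV} M. Egidi and I. Veseli\'c, Sharp geometric condition for null-controllability of the heat equation on $\R^d$ and consistent estimates on the control cost, Arch. Math. 111 (2018).

\bibitem{Fo} G. B. Folland, Harmonic Analysis in Phase Space, Princeton University Press, 1989.

\bibitem{Gar} J. B. Garnett, Bounded Analytic Functions, Academic Press, 1981.

\bibitem{GJM} W. Green, B. Jaye and M. Mitkovski, Uncertainty principles associated to sets satisfying the geometric control condition, J. Geom. Anal. 32 (2022).

\bibitem{GK} W. Green and P. Kleinhenz, Observability of Schr\"odinger equations in Euclidean space, arXiv:2604.11695.

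\bibitem{GSW} L. Guth, N. Solomon and H. Wang, Incidence estimates for well spaced tubes, Geom. Funct. Anal. 29 (2019).

\bibitem{HJ} V. Havin and B. J\"oricke, The Uncertainty Principle in Harmonic Analysis, Springer, 1994.

\bibitem{HWW} S. Huang, G. Wang and M. Wang, Observable sets, potentials and Schr\"odinger equations, Comm. Math. Phys. 395 (2022).

\bibitem{Kov} O. Kovrijkine, Some results related to the Logvinenko--Sereda theorem, Proc. Amer. Math. Soc. 129 (2001).

\bibitem{LM} K. Le Balc'h and J. Martin, Observability estimates for the Schr\"odinger equation in the plane with periodic bounded potentials from measurable sets, arXiv:2304.08050.

\bibitem{LY} K. Le Balc'h and J. Yu, Application of uncertainty principles for decaying densities to the observability of the Schr\"odinger equation, arXiv:2602.18371.

\bibitem{MPS} J. Martin and K. Pravda-Starov, Geometric conditions for the exact controllability of fractional free and harmonic Schr\"odinger equations, J. Evol. Equ. 21 (2021).

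\bibitem{Pr} A. Prouff, Observability of the Schr\"odinger equation with subquadratic confining potential in the Euclidean space, arXiv:2307.00839.

\bibitem{SSY} P. Su, C. Sun and X. Yuan, Quantitative observability for one-dimensional Schr\"odinger equations with potentials, J. Funct. Anal. 288 (2025).

\bibitem{Tao} T. Tao, A pseudoconformal compactification of the nonlinear Schr\"odinger equation and applications, New York J. Math. 15 (2009).

\bibitem{Tau} M. T\"aufer, Controllability of the Schr\"odinger equation on unbounded domains without geometric control condition, ESAIM Control Optim. Calc. Var. 29 (2023).

\bibitem{WWZZ} G. Wang, M. Wang, C. Zhang and Y. Zhang, Observable set, observability, interpolation inequality and spectral inequality for the heat equation in $\R^n$, J. Math. Pures Appl. 126 (2019).

\bibitem{WWZ} G. Wang, M. Wang and Y. Zhang, Observability and unique continuation inequalities for the Schr\"odinger equation, J. Eur. Math. Soc. 21 (2019).

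\bibitem{Wun} J. Wunsch, Periodic damping gives polynomial energy decay, Math. Res. Lett. 24 (2017).

\end{thebibliography}

\end{document}
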